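\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Quasicrystals as equilibrium states]{Icosahedral quasicrystals as equilibrium states of isotropic interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\M{\mathcal M}
\def\OO{\mathcal O}
\def\F{\mathcal F}
\def\E{\mathsf E}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\begin{abstract}
We construct a radial pair potential for identical hard-core particles in $\R^3$ such that, at every sufficiently low positive temperature, every ergodic equilibrium state is an icosahedral quasicrystal. Its configurations stay close to a quasiperiodic model set throughout space, and it has Bragg peaks at exactly the icosahedral positions. The same holds in the plane with tenfold symmetry. The potential has an oscillating, conditionally summable tail. If a three-body term is allowed, the interaction can be taken absolutely summable and invariant under all isometries, and the conclusion holds up to a small linear strain.
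\end{abstract}

\maketitle

\section{Introduction}

We ask whether a quasicrystal can be the equilibrium phase of identical particles in Euclidean space whose interaction is invariant under all rigid motions. Theorem \ref{main} shows that it can, with icosahedral order in dimension three and decagonal order in dimension two. The conclusion holds for \emph{every} equilibrium state at \emph{every} sufficiently low positive temperature. There is one species of particle, and there is no underlying lattice or external field.

The question goes back to the discovery of icosahedral order \cite{SBGC, LS}. It is the aperiodic counterpart of the crystallization problem surveyed in \cite{Ra, BL}. Simulations show that one-component systems with oscillating radial potentials can form dodecagonal \cite{Dz} and icosahedral \cite{EDPG} structures. They cannot distinguish a true equilibrium quasicrystal from a metastable state, or from a periodic crystal with a very large cell. We know of no earlier proof that such an equilibrium phase exists.

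The closest rigorous results concern spins on a fixed lattice. Van Enter and Mi\c{e}kisz \cite{vEM} obtained non-periodic Gibbs states for summable many-body interactions, and van Enter and Zegarli\'nski \cite{vEZ} did so for one-dimensional pair interactions. Mi\c{e}kisz and Taati \cite{MT} recently obtained them for finite-range interactions on $\Z^4$. In these models the lattice supplies the orientation and the positions, and no continuous symmetry is broken. In the continuum, S\"ut\H{o} \cite{Su} found periodic and aperiodic ground states for band-limited pair potentials. Phase transitions for radial pair potentials in $\R^3$ were constructed in \cite{OA}, where the conclusion is a singularity of the free energy.

Our interactions have long range and are not explicit. The pair potential is $o(|x|^{-(d+1)/2})$ and has a bounded Fourier transform. This gives the usual thermodynamic limit, but we do not obtain absolute integrability. The absolutely summable version needs a three-body term. We do not settle the question for short-range pair potentials. In the plane some slow decay is to be expected, in view of the Mermin--Wagner theorem of \cite{Ri}.

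Our approach comes from Kucherenko and Thompson \cite{KT}. They apply Israel's theorem on tangent functionals \cite{Is} inside a chosen space of potentials to obtain one equilibrium state with a prescribed property. They then add a penalty that removes all competing equilibrium states. Israel's theorem is also the tool in \cite{vEM}. We alternate these two operations infinitely often in Proposition \ref{tangent}. This forces all equilibrium states to satisfy an inequality about correlations at infinite distance.

It remains to find such an inequality which is invariant under rotations and implies quasiperiodicity. We first use Galois conjugation and the isodiametric inequality to characterize a model set by its distances. Forbidden distances were used to characterize Sturmian sequences in \cite{vEKM}. For pair potentials, we then reward diffraction on finitely many exact spheres, an idea related to the mean-field models of \cite{BDL}. A field with spectrum on a sphere obeys conservation laws, and we use them, in the spirit of compensated compactness \cite{Ta}, to turn local order into global order. For three-body potentials, we instead reward collinear triples divided in the golden ratio, and adapt Furstenberg's proof of Roth's theorem \cite{Fu}.

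Section \ref{s.prelim} contains the tools. The theorem is stated and proved in \S\ref{s.main}, and \S\ref{s.app} derives consequences for Gibbs measures and diffraction.

\section{Preliminaries}\label{s.prelim}

\subsection{Equilibrium states and tangent functionals}
Throughout, $d\in\{2,3\}$. Let $\Omega$ be the space of subsets of $\R^d$ whose points are at mutual distance at least $1$. It is compact and metrizable in the vague topology. Let $\M$ be the compact set of translation-invariant probability measures on $\Omega$, and let $\rho(P)$ be the particle density of $P\in\M$. For a cube $Q$, let $\Pi_Q$ be the unit Poisson process in $Q$ and let $P_Q$ be the law of $\omega\cap Q$. The specific relative entropy
\[
I(P)=\lim_{|Q|\to\infty}|Q|^{-1}\Ent(P_Q\mid\Pi_Q)\in[0,\infty]
\]
exists, and is affine and lower semi-continuous \cite{GZ}.

Let $H$ be a Hamiltonian on finite configurations whose mean energy
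\[
V(P)=\lim_{|Q|\to\infty}|Q|^{-1}\int H(\omega\cap Q)\,dP
\]
exists and is continuous on $\M$. An \emph{equilibrium state} at temperature $T>0$ is a minimizer of $TI+V$. Equilibrium states exist, and they are the tangents to the pressure. Since $TI+V$ is affine and lower semi-continuous, almost every ergodic component of an equilibrium state is an equilibrium state.

The following is our version of the argument of \cite{Is, KT}. Its point is that $F$ need not be continuous.

\begin{prop}\label{tangent}
Let $F_1,F_2,\dots$ be uniformly bounded continuous functions on $\M$ which converge pointwise to $F$. Suppose that each $P\in\M$ is a limit of measures $P_i$ with $I(P_i)<\infty$ and $F(P_i)\to F(P)$. Then for every $\varepsilon>\inf F$ there are $T_0>0$ and a summable sequence $c_j\ge0$ such that, for all $T\in(0,T_0]$, every minimizer $P$ of $TI+\sum_jc_jF_j$ satisfies $F(P)\le\varepsilon$.
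\end{prop}

\begin{proof}
Let $B\ge1$ bound all $|F_j|$. Choose $P_0$ with $I(P_0)<\infty$ and $\gamma\in(0,1)$ with $F(P_0)+2\gamma\le\varepsilon$. Put
\[
\gamma_n=2^{-n}\gamma,\quad t_1=1,\quad \eta_n=t_n\gamma_n,\quad t_{n+1}=\frac{\eta_n}{4B},\quad a_n=F(P_0)+2\sum_{i<n}\gamma_i,
\]
and choose $T_0$ with $T_0I(P_0)\le\eta_1$. We construct convex combinations $\Phi_n$ of $\{F_j:j\ge n\}$ and finite sets $\Sigma_n\subset\M$. With $\Psi_{n,T}=TI+\sum_{i<n}t_i\Phi_i$ and the convention $0\cdot\infty=0$, they will satisfy:
\begin{enumerate}
\item[(i)] for each $T\in[0,T_0]$, some $P\in\Sigma_n$ has $\Psi_{n,T}(P)\le\inf\Psi_{n,T}+\eta_n$ and $F(P)\le a_n$;
\item[(ii)] $|\Phi_n-F|\le\gamma_n$ on $\Sigma_n$.
\end{enumerate}
The set $\Sigma_1=\{P_0\}$ satisfies (i). Suppose (i) holds for $n$, and let $\eta=\eta_{n+1}/3$ and $e(T)=\inf(\Psi_{n,T}+t_nF)$. By hypothesis, the infimum may be restricted to $\{I<\infty\}$, also when $T=0$. Thus $e$ is an infimum of non-decreasing affine functions, and is continuous on $[0,T_0]$. By compactness there is a finite set $\Sigma_{n+1}\subset\{I<\infty\}$ such that for each $T$, some $P\in\Sigma_{n+1}$ satisfies
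\begin{equation}\label{near}
\Psi_{n,T}(P)+t_nF(P)\le e(T)+\eta.
\end{equation}
Comparing $P$ with the measure in (i) gives $F(P)\le a_n+(\eta_n+\eta)/t_n\le a_{n+1}$.

Choose $j_0\ge n$ such that $|F_j-F|\le\min(\gamma_n,\eta/t_n)$ on $\Sigma_n\cup\Sigma_{n+1}$ for $j\ge j_0$. The function
\[
\psi=t_n^{-1}\sup_{0\le T\le T_0}\big(e(T)-\Psi_{n,T}\big)
\]
is bounded and upper semi-continuous, and $\psi\le F$. Hence $\lim_j\int(\psi-F_j)\,d\lambda\le0$ for every probability measure $\lambda$ on $\M$. By the minimax theorem, some convex combination $\Phi_n$ of $\{F_j:j\ge j_0\}$ satisfies $\psi-\Phi_n\le\eta/t_n$ on $\M$. This says that $\Psi_{n+1,T}\ge e(T)-\eta$ everywhere. The measure in \eqref{near} has $\Psi_{n+1,T}(P)\le e(T)+2\eta$. We have proved (ii) for $n$ and (i) for $n+1$.

Define $c_j$ by $\sum c_jF_j=\sum t_n\Phi_n$, and let $P$ be a minimizer at $T\in(0,T_0]$. The oscillation of $\sum_{i>n}t_i\Phi_i$ is at most $\eta_n$. If $P'$ is the measure in (i), then
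\begin{align*}
\Psi_{n,T}(P)+t_n\Phi_n(P)&\le\Psi_{n,T}(P')+t_n\Phi_n(P')+\eta_n\\
&\le\Psi_{n,T}(P)+2\eta_n+t_n(a_n+\gamma_n).
\end{align*}
So $\Phi_n(P)\le a_n+3\gamma_n$. Letting $n\to\infty$ gives $F(P)\le\varepsilon$.
\end{proof}

\subsection{Diffraction}
For $P\in\M$, let $U_tf(\omega)=f(\omega-t)$, and write $U_t=\int e^{ik\cdot t}\,d\E(k)$ on $L^2(P)$. Put $\Op(\varphi)=\int\varphi\,d\E$. If $\varphi$ is a Schwartz function with inverse Fourier transform $\check\varphi$, then $\Op(\varphi)=\int\check\varphi(-t)U_t\,dt$ also acts on $L^1(P)$.

For $m\in C_c^\infty(\R^d)$, the function $X[m](\omega)=\sum_{x\in\omega}\check m(-x)$ is continuous on $\Omega$. Its spectral measure is $|m|^2\nu_P$, where $\nu_P$ is the \emph{diffraction measure} of $P$. The map $P\mapsto\nu_P$ is vaguely continuous. For each $k$, the limit
\begin{equation}\label{FB}
\hat\omega(k)=\lim_{r\to\infty}|B_r|^{-1}\sum_{x\in\omega\cap B_r}e^{-ik\cdot x}
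\end{equation}
exists almost surely, and $\E(\{k\})X[m]=m(k)\hat\omega(k)$. If $P$ is ergodic, eigenvalues are simple, eigenfunctions have constant modulus, and $\nu_P(\{k\})=|\hat\omega(k)|^2$. An atom of $\nu_P$ is a \emph{Bragg peak}.

\begin{lem}\label{jitter}
For each $P\in\M$ there are $P_i\to P$ with $I(P_i)<\infty$, and stationary couplings $(\omega,\omega_i)$ of $P$ and $P_i$, such that $X[m](\omega_i)-X[m](\omega)\to0$ in $L^2$ for every $m$.
\end{lem}

\begin{proof}
Take a grid of cubes of side $i$ with a uniformly random offset. Delete the points within distance $1$ of the boundary of their cube. Dilate the others about the centre of their cube by the factor $1+i^{-2}$. Then move each independently by a uniform vector in the ball of radius $i^{-2}/2$. For large $i$ the result $\omega_i$ lies in $\Omega$. The deleted points have density $O(1/i)$ and the others move by $O(1/i)$, which gives the convergence. Given $\omega$ and the grid, the points are uniform in disjoint balls. So the law of $\omega_i\cap Q$ has density at most $e^{C_i|Q|}$ with respect to $\Pi_Q$.
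\end{proof}

Let $\mathfrak m$ be a smooth matrix-valued function on $\R^d\setminus\{0\}$, homogeneous of degree zero, and set $\mathfrak m(0)=0$. We say that $\mathfrak m$ \emph{annihilates} a vector-valued function $\tilde Y\in L^1(P)$ if $\Op(\mathfrak m\varphi)\tilde Y=0$ for all $\varphi\in C_c^\infty(\R^d\setminus\{0\})$.

\begin{lem}\label{CZ}
If $|Y|\le1$ and $\mathfrak m$ annihilates $\tilde Y$, then $\|\Op(\mathfrak m)Y\|_2\le C\|Y-\tilde Y\|_1^{1/3}$, where $C$ depends only on $\mathfrak m$.
\end{lem}

\begin{proof}
Take $\varphi\in C_c^\infty$ equal to $1$ near $0$, and let $\mathfrak m_j(\xi)=\mathfrak m(\xi)(\varphi(\xi/j)-\varphi(j\xi))$. By the Mikhlin multiplier theorem, these multipliers are of weak type $(1,1)$ and bounded on $L^4(\R^d)$, uniformly in $j$. By Calder\'on's transference principle \cite{Ca}, the operators $\Op(\mathfrak m_j)$ satisfy the same bounds on $(\Omega,P)$. Put $\eta=\|Y-\tilde Y\|_1$. Since $\Op(\mathfrak m_j)\tilde Y=0$,
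\[
P\big(|\Op(\mathfrak m_j)Y|>\lambda\big)\le C\min(\eta\lambda^{-1},\lambda^{-4}).
\]
Integrating gives $\|\Op(\mathfrak m_j)Y\|_2^2\le C\eta^{2/3}$. Now let $j\to\infty$.
\end{proof}

Let $\tau=(1+\sqrt5)/2$, so that $1+\tau=\tau^2$. The next lemma is a variant of the basic computation in \cite{Fu}.

\begin{lem}\label{roth}
If $P$ is ergodic and $f,g$ are bounded, then in $L^1(P)$
\[
\lim_{j\to\infty}\avg_{|t|\le j}\,U_{\tau t}f\cdot U_{-t}g=\sum_k\E(\{k\})f\cdot\E(\{\tau k\})g.
\]
\end{lem}

\begin{proof}
The projection onto the discrete spectrum is a conditional expectation, so it preserves boundedness. For functions with discrete spectrum, the formula follows by approximating in $L^2$ by finite sums of eigenfunctions. Suppose that $f$ or $g$ has continuous spectrum, and put $u_t=U_{\tau t}f\cdot U_{-t}g$. Then
\[
\langle u_{t+h},u_t\rangle=\int U_{\tau^2t}(U_{\tau h}f\cdot\bar f)\,(U_{-h}g\cdot\bar g)\,dP.
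\]
Its average over $t$ tends to $\langle U_{\tau h}f,f\rangle\langle U_{-h}g,g\rangle$. By Wiener's lemma, the modulus of this has mean zero in $h$. Van der Corput's lemma shows that the averages of $u_t$ tend to zero.
\end{proof}

We also use the following remark. Suppose $P_n\to P_\infty$, and $\phi$ is a Borel map from $\Omega$ to a compact metric space. Then there are Borel maps $\phi_n$ such that the law of $(\omega,\phi_n(\omega))$ under $P_n$ converges to the law of $(\omega,\phi(\omega))$ under $P_\infty$. To see this, approximate $\phi$ in probability by simple functions whose level sets have $P_\infty$-null boundary, and take a diagonal sequence. We call $(\phi_n)$ a \emph{transfer} of $\phi$.

\subsection{Model sets}\label{s.model}
We refer to \cite{BG} for model sets and to \cite{Hu} for root systems. Let $\OO=\Z[\tau]$, with Galois conjugation $a\mapsto a'$. Let $R\subset\R^d$ be the root system $H_d$, scaled so that roots have squared length $2$. It consists of the $10$ vertices of a decagon if $d=2$, and the $30$ vertices of an icosidodecahedron if $d=3$. Let $\Gamma\subset O(d)$ be its symmetry group and $M$ its $\OO$-span.

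An \emph{even module} is the $\OO$-span $L$ of a basis of $\R^d$ such that $x\cdot y\in\OO$ and $|x|^2\in2\OO$ for all $x,y\in L$. Conjugating coordinates gives a map $x\mapsto x^*$ with dense image in a second copy of $\R^d$. This copy carries a non-degenerate bilinear form with $\langle x^*,y^*\rangle=(x\cdot y)'$. We call $L$ \emph{definite} if this form is positive definite, and we then use orthonormal coordinates for it. Let $\disc L$ be the field norm of the Gram determinant of $L$. The lattice $\tilde L=\{(x,x^*):x\in L\}\subset\R^{2d}$ of a definite module has covolume $5^{d/2}(\disc L)^{1/2}$.

The module $M$ is even and definite. Its Gram determinant is $3-\tau$ if $d=2$ and $2\tau^{-2}$ if $d=3$, so $\disc M$ is $5$ or $4$ respectively.

\begin{lem}\label{modules}
A definite even module $L$ has $\disc L\ge\disc M$, and it has at most $\#R$ vectors of squared length $2$. If it has exactly $\#R$ such vectors, then $L=OM$ for some $O\in O(d)$.
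\end{lem}

\begin{proof}
For $d=3$, the determinant of a symmetric matrix with even diagonal lies in $2\OO$, so $\disc L\ge4$. For $d=2$, the determinant is a totally positive element $4ac-b^2$. If its norm were less than $5$, it would equal $u^2$ or $2u^2$ for a unit $u$. Then $-1$ or $-2$ would be a square modulo $4\OO$. But the squares modulo $4\OO$ are $0$, $1$, $1+\tau$ and $2+3\tau$.

The vectors of squared length $2$ form a finite root system. Their inner products lie in $\OO$, so the Coxeter labels are $2$, $3$ or $5$. By the classification in rank at most $d$, there are at most $\#R$ roots, with equality only for $H_d$. In that case $L\supset OM$, and the bound on $\disc L$ gives $L=OM$.
\end{proof}

Let $W$ be the closed ball of diameter $D\in(\sqrt2,2)$ centred at $0$. For a coset $s\in\T=\R^{2d}/\tilde M$, define the \emph{model set}
\[
\Lambda(s)=\{x\in\R^d:(x,w)\in s\text{ for some }w\in W\}.
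\]
Then $\Lambda(s)-t=\Lambda(s-(t,0))$. This action of $\R^d$ on $\T$ is free and uniquely ergodic. The map $\Lambda$ is injective, and it is continuous at almost every $s$. The squared distances in $\Lambda(s)$ belong to the discrete set
\[
\mathcal D=\{a\in2\OO:a>0,\ 0<a'\le D^2\}.
\]
Such an $a$ has $aa'\ge4$, so $a\ge4/D^2>1$ and $\Lambda(s)\in\Omega$. Let $P_*\in\M$ be the image of Haar measure under $\Lambda$, and let $\rho_*=\rho(P_*)$. The measure $P_*$ is $\Gamma$-invariant. Let $\M_*$ be the compact set of mixtures of the measures $OP_*$, $O\in O(d)$.

The \emph{Fourier module} is
\[
\F=\tfrac{2\pi}{\sqrt5}\{y\in\R^d:y\cdot x\in\OO\text{ for all }x\in M\}.
\]
It is a dense $\Gamma$-invariant $\OO$-module. Each $G\in\F$ is the first coordinate of a unique point $(G,G^*)$ of the lattice dual to $\tilde M$. It defines a character $\chi_G(s)=e^{-i(G,G^*)\cdot s}$, which is an eigenfunction with eigenvalue $G$. Poisson summation gives, in $L^2(\T)$,
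\begin{equation}\label{poisson}
X[m](\Lambda(s))=\sum_{G\in\F}m(G)a(G)\chi_G(s),\qquad a(G)=\frac{\rho_*}{|W|}\int_We^{iG^*\cdot w}\,dw.
\end{equation}
In particular $\nu_{P_*}=\sum a(G)^2\delta_G$. By conjugation, $|G|$ determines $|G^*|$. Hence each \emph{shell} $\F\cap\{|k|=r\}$ is finite, and $a$ takes a single real value $a(r)$ on it. We fix $D$ outside a countable set, so that $a(G)\ne0$ for all $G$.

The set $\mathcal R=\frac{2\pi}{\sqrt5}R$ is a full shell. Indeed, if $\frac{2\pi}{\sqrt5}y\in\F$ and $|y|^2=2$, then $M+\OO y$ is a definite even module. Lemma \ref{modules} shows that it equals $M$ and that $y\in R$.

Choose a radial Schwartz function $u_0\ge0$ which vanishes exactly where $|x|^2\in\mathcal D$. Choose a radial $u_1\in C_c^\infty$ which equals $1$ where $|x|^2=2$ and vanishes where $|x|^2\in\mathcal D\setminus\{2\}$. Let $e_i(P)$ be the mean energy of the Hamiltonian $\sum_{x\ne y}u_i(x-y)$.

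\begin{prop}\label{local}
If $e_0(P)=0$, then $\rho(P)\le\rho_*$. If also $\rho(P)=\rho_*$, then $e_1(P)\le e_1(P_*)$, with equality only if $P\in\M_*$.
\end{prop}

\begin{proof}
Almost surely, all squared distances in $\omega$ lie in $\mathcal D$. Consider such an $\omega$ with positive density, translated to contain $0$. By polarization, the inner products of its points lie in $\OO$. Its $\OO$-span $L$ is contained in the $\OO$-dual of any basis of $\R^d$ chosen from $\omega$. Since $\OO$ is a principal ideal domain, $L$ is an even module.

Let $C$ be the closure of $\{x^*:x\in\omega\}$. Then $0\le\langle p-q,p-q\rangle\le D^2$ for $p,q\in C$. So the products of points of $C$ with a fixed basis are bounded, and $C$ is compact. By equidistribution, the density of $\omega$ is at most $|C|/\operatorname{covol}\tilde L$. Thus $|C|>0$, so $C-C$ contains a neighbourhood of $0$, and $L$ is definite. Now $C$ has Euclidean diameter at most $D$. The isodiametric inequality gives $|C|\le|W|$, with equality only if $C$ is a ball of diameter $D$. With Lemma \ref{modules}, this shows that the density of $\omega$ is at most $\rho_*$.

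Suppose $\rho(P)=\rho_*$. Then almost surely $C$ is such a ball, $\disc L=\disc M$, and $\omega$ has full density in $\bar\omega=\{x\in L:x^*\in C\}$. Undoing the translation, $\bar\omega$ is an equivariant function of $\omega$. The stationary process $\bar\omega\setminus\omega$ has density zero, so it is empty.

Each $\alpha\in L$ with $|\alpha|^2=2$ has $|\alpha^*|^2=2$. It therefore occurs as a difference in $\omega$ with frequency $|C\cap(C+\alpha^*)|/\operatorname{covol}\tilde L$. This is a constant independent of $\alpha$ and $\omega$, and it is positive because $D>\sqrt2$. Lemma \ref{modules} gives $e_1(P)\le e_1(P_*)$. In the case of equality, $\omega=O\Lambda(s)$ almost surely. The coset $O\Gamma$ is an invariant function of $\omega$, and unique ergodicity on $\T$ gives $P\in\M_*$.
\end{proof}

\begin{cor}\label{penalty}
Let $\mathcal U$ be an open neighbourhood of $\M_*$ and let $\varepsilon,B>0$. There are constants $A_0,A_1,A_2>0$ such that
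\[
\ell=A_0e_0+A_1(\rho_*-\rho)+A_2(e_1(P_*)-e_1)
\]
satisfies $\ell\ge-\varepsilon$ on $\M$ and $\ell\ge B$ outside $\mathcal U$.
\end{cor}

\begin{proof}
On a compact space, suppose $\psi\ge0$ is continuous, and $g$ is upper semi-continuous and negative on $\{\psi=0\}$. Then $A\psi>g$ for large $A$. Let $g$ equal $-\varepsilon$ on $\mathcal U$ and $B$ elsewhere. Apply this fact first on $\{e_0=0,\ \rho=\rho_*\}$ to choose $A_2$, then on $\{e_0=0\}$ to choose $A_1$, and then on $\M$ to choose $A_0$. At each stage subtract from $g$ the terms already chosen.
\end{proof}

\section{Main Result}\label{s.main}

Fix $\delta\in(0,1/2)$. Given two configurations, call a point of either one \emph{unmatched} if the other has no point within distance $\delta$ of it. The configurations are \emph{$\delta$-close} if the unmatched points have upper density at most $\delta$.

An ergodic $P\in\M$ is a \emph{$\delta$-quasicrystal with matrix $A\in GL_d(\R)$} if there is a Borel map $\sigma$, from an invariant set of full measure to $\T$, such that:
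\begin{enumerate}
\item $\sigma(\omega-t)=\sigma(\omega)-(A^{-1}t,0)$;
\item $\sigma(\omega)$ is unchanged when finitely many points are added or removed;
\item almost surely, $\omega$ is $\delta$-close to $A\Lambda(\sigma(\omega))$.
\end{enumerate}
Thus a single model set describes the configuration in all of space.

\begin{thm}\label{main}
Let $d\in\{2,3\}$ and $\delta\in(0,1/2)$. For each of the following two classes, there are a Hamiltonian $H$ in the class and $T_0>0$ such that, for every $T\in(0,T_0]$, every ergodic equilibrium state is a $\delta$-quasicrystal.
\begin{enumerate}
\item[(a)] $H(\omega)=\sum_{\{x,y\}\subset\omega}v(x-y)-\mu\,\#\omega$. Here $v$ is smooth and radial, its Fourier transform is bounded and continuous, and $v(x)=o(|x|^{-(d+1)/2})$. In this case the matrix $A$ is orthogonal.
\item[(b)] $H(\omega)=\sum_{\{x,y\}\subset\omega}v_2(x,y)+\sum_{\{x,y,z\}\subset\omega}v_3(x,y,z)-\mu\,\#\omega$. Here $v_2$ and $v_3$ are continuous and invariant under all isometries, and
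\[
\sup_{x\in\R^d,\ \omega\in\Omega}\Big(\sum_{y\in\omega}|v_2(x,y)|+\sum_{y,z\in\omega}|v_3(x,y,z)|\Big)<\infty.
\]
In this case $A$ is within $\delta$ of an orthogonal matrix.
\end{enumerate}
\end{thm}

Corollary \ref{penalty} alone cannot give this. Every neighbourhood of $\M_*$ contains polycrystals with large grains, and these have no long-range order. We need a second functional which sees infinite distances.

\subsection{Two functionals of infinite range}
Fix an $\OO$-basis $b_1,\dots,b_d$ of $\F$, so that $\mathcal B=\{b_i,\tau b_i\}$ is a $\Z$-basis. Fix an even $\zeta\in C_c^\infty(-1,1)$ which equals $1$ near $0$ and is non-increasing on $[0,1)$. For a shell of radius $r$ and small $\eta>0$, put
\[
u_r^\eta=a(r)^{-1}X\big[\zeta\big((|k|-r)/\eta\big)\big].
\]
This is a real continuous function on $\Omega$.

\emph{Case} (a). Let $S=\{G\in\F:0<|(G,G^*)|\le K\}$. The constant $K$ depends only on $d$ and is fixed in Step 2 below. We take it large enough that $S$ contains $\mathcal R$, $\mathcal B$, and all sums of two elements of $\mathcal B$. Let $\Sigma$ be the union of the spheres about $0$ which meet $S$. Let $\beta_j(k)=\sum_r\zeta(j(|k|-r))$, summed over their radii. We consider only $j\ge j_0$, where the summands have disjoint supports which avoid $0$. Define
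\[
J_j(P)=\int X[\beta_j]^2\,dP=\int\beta_j^2\,d\nu_P,\qquad J(P)=\lim_jJ_j(P)=\nu_P(\Sigma).
\]

\emph{Case} (b). Let $r_i=|b_i|$, and let $N_i$ be the size of the shell of radius $r_i$. Since $\tau$ is a unit, the shells of radii $\tau r_i$ and $\tau^2r_i$ have the same size. Define
\[
J_j^\eta(P)=\sum_{i=1}^d\ \avg_{|t|\le j}\int U_{\tau t}u_{r_i}^\eta\cdot U_{-t}u_{\tau r_i}^\eta\cdot u_{\tau^2r_i}^\eta\,dP.
\]
The limit $J^\eta(P)=\lim_jJ_j^\eta(P)$ exists by Lemma \ref{roth} and the ergodic decomposition. By \eqref{poisson}, $J^\eta(P_*)\to\sum N_i$ as $\eta\to0$.

\begin{prop}\label{rigid}
Let $P_n$ be ergodic, with $P_n\to P_\infty\in\M_*$. Suppose that either
\begin{enumerate}
\item[(a)] $\liminf J(P_n)\ge J(P_*)$, or
\item[(b)] $\liminf J^{\eta_n}(P_n)\ge\sum N_i$ for some $\eta_n\to0$.
\end{enumerate}
Then, along a subsequence, $P_n$ is a $\delta$-quasicrystal with a matrix $A_n$ that converges to an orthogonal matrix. In case \textup{(a)}, each $A_n$ is orthogonal.
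\end{prop}

\begin{proof}
Write $\nu_n=\nu_{P_n}$ and $P_\infty=\int OP_*\,d\lambda(O)$, with diffraction measure $\nu_\infty$. Norms and variances are taken under $P_n$ unless stated otherwise.

In each case we first show that $O\Gamma$ is $\lambda$-almost surely constant. After a common rotation, we may then assume $P_\infty=P_*$. We let $(s_n)$ be a transfer of $\Lambda^{-1}$ and put $f_G=\chi_G\circ s_n$. With $X_{G,\kappa}=a(G)^{-1}X[\zeta(|k-G|/\kappa)]$, formula \eqref{poisson} gives
\begin{equation}\label{filter}
\lim_{\kappa\to0}\lim_{n\to\infty}\|X_{G,\kappa}-f_G\|_2=0.
\end{equation}
We then prove the following statement.
\begin{enumerate}
\item[($\dagger$)] There are linear maps $L_n\to\mathrm{Id}$, orthogonal in case (a), such that for each $G\in\mathcal B$ the $L^2(P_n)$-distance from $f_G$ to the eigenspace of $L_nG$ tends to $0$.
\end{enumerate}

\smallskip
\emph{Step 1: the orientation in case} (a).
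Vague convergence gives $\limsup\nu_n(C)\le\nu_\infty(C)$ for every compact $C$. By hypothesis, the mass of each sphere in $\Sigma$ therefore converges to its mass under $\nu_\infty$. For the radius $r$ of such a sphere, it follows that
\begin{equation}\label{offsphere}
\lim_{\eta\to0}\limsup_{n\to\infty}\nu_n\big\{k:0<\big||k|-r\big|\le\eta\big\}=0.
\end{equation}

Let $q=12$ if $d=2$ and $q=8$ if $d=3$, and put $p(y)=\sum_{G\in\mathcal R}(G\cdot y)^q$. The invariants of $\Gamma$ are generated in degrees $2,10$ if $d=2$, and in degrees $2,6,10$ if $d=3$. Hence $p$ belongs to the space $\mathcal P$ of homogeneous polynomials of degree $q$ which are divisible by $|y|^2$.

The stabilizer of $p$ in $O(d)$ is $\Gamma$. For $d=2$, the restriction of $p$ to the circle is $c+c'\cos10\theta$ with $c'\ne0$. For $d=3$, the group $\Gamma$ is a maximal proper closed subgroup of $O(3)$, so we only need to see that $p$ is not radial. Take $y$ along a root. The eighth powers of the cosines of its angles with the $30$ roots sum to
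\[
2+8\cdot2^{-8}(\tau^8+1+\tau^{-8})=7/2,
\]
whereas the average of this sum over all directions is $30/9$.

For real $\xi\ne0$, the operator $\mathcal A(\xi)=\xi\cdot\nabla_y$ is injective on $\mathcal P$. Indeed, a polynomial in its kernel is constant on each complex line $y+\mathbb C\xi$ with $y\perp\xi$, and each such line contains a zero of $\sum y_i^2$. Choose a left inverse $\mathcal A^+(\xi)$ of $\mathcal A(\xi)|_{\mathcal P}$ which is smooth and homogeneous of degree $-1$ in $\xi$. Then $\mathfrak m=\mathcal A^+\mathcal A$ acts on all homogeneous polynomials of degree $q$, and it is the identity on $\mathcal P$.

Let $\nabla$ be the generator of $U$. For a real $u\in L^2$ with compact spectrum, define the random polynomial
\[
w[u](y)=(2i)^{-q}\sum_{l=0}^q(-1)^l\binom ql\,(y\cdot\nabla)^{q-l}u\cdot(y\cdot\nabla)^lu.
\]
Along an orbit, this is $(y\cdot(\nabla_1-\nabla_2)/2i)^q\,u(x_1)u(x_2)$ evaluated at $x_1=x_2$. We have $(\nabla_1+\nabla_2)\cdot(\nabla_1-\nabla_2)=\Delta_1-\Delta_2$. So if the spectrum of $u$ lies on a sphere about $0$, then
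\[
\textstyle\sum_i\nabla_i\,\partial_{y_i}w[u]=0.
\]
In that case $\mathfrak m$ annihilates $w[u]$.

Let $r$ be the radius of $\mathcal R$. Choose a radial $\varphi\in C_c^\infty$ with $\varphi(0)=1$ whose support contains no non-zero difference of points of any rotation of $\mathcal R$. Put
\[
Y^\eta=\Op(\varphi)w[u_r^\eta],\qquad \tilde Y^\eta=\Op(\varphi)w\big[\E(\{|k|=r\})u_r^\eta\big].
\]
Then $Y^\eta$ is a continuous function on $\Omega$, and $\mathfrak m$ annihilates $\tilde Y^\eta$. By \eqref{offsphere} and Cauchy--Schwarz,
\[
\lim_{\eta\to0}\limsup_n\|Y^\eta-\tilde Y^\eta\|_1=0.
\]
Under $P_\infty$ we have $\omega=O\Lambda(s)$. As $\eta\to0$, the function $u_r^\eta$ tends to $\sum_{G\in\mathcal R}\chi_G(s)$ in $L^2(P_\infty)$, together with all its derivatives. The operator $\Op(\varphi)$ keeps only the products of terms with opposite frequencies. Hence $Y^\eta\to Y:=p\circ O^{-1}$ in $L^1(P_\infty)$.

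Let $(Y_n)$ be a transfer of $Y$, with values in the compact orbit of $p$ in $\mathcal P$. We have shown that the $L^1$-distance from $Y_n$ to the functions annihilated by $\mathfrak m$ tends to $0$. Since $P_n$ is ergodic, $\Op(\mathfrak m)Y_n=Y_n-\int Y_n\,dP_n$. Lemma \ref{CZ} gives $\Var Y_n\to0$. So $Y$ is almost surely constant, and so is $O\Gamma$.

\smallskip
\emph{Step 2: the phases in case} (a).
We now assume $P_\infty=P_*$. For $G\in S$ and $t\in\R^d$, put
\[
Z_G=U_tf_G\cdot\bar f_G=\chi_G(\sigma_t),\qquad \sigma_t(\omega)=s_n(\omega-t)-s_n(\omega).
\]
Let $\mathcal V(t)=\avg_{G\in S}\Var Z_G$. We show that $\sup_t\mathcal V(t)\to0$ as $n\to\infty$. In this step, $C$ denotes constants independent of $K$, $n$ and $t$, and $o(1)$ is uniform in $t$.

Let $\mathcal C_G=\{\xi:|\xi\cdot G|\le2\kappa|\xi|\}$. Fix $\kappa$ so small that for every $\xi\ne0$, the set $\{G\in S:\xi\in\mathcal C_G\}$ lies in a hyperplane of $\R^d$. This is possible because $S$ is finite. The corresponding points $(G,G^*)$ lie in a hyperplane of $\R^{2d}$. So each $\xi\neq0$ belongs to at most $C\,\#S/K$ of the cones.

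By \eqref{filter} and \eqref{offsphere}, there is $\tilde f_G$ with $\|f_G-\tilde f_G\|_2\to0$ whose spectrum lies in the cap
\begin{equation}\label{cap}
\{k:|k|=|G|,\ |k-G|\le\kappa\}.
\end{equation}
If $k,k'$ lie in this cap, then $(k-k')\cdot(k+k')=0$, so $|(k-k')\cdot G|\le\kappa|k-k'|$. Along almost every orbit, the Fourier transform of $U_t\tilde f_G\cdot\overline{\tilde f_G}$ is supported on such differences. This product is therefore annihilated by any multiplier vanishing on $\{|\xi\cdot G|\le\frac32\kappa|\xi|\}$. It is within $o(1)$ of $Z_G$ in $L^1$. Lemma \ref{CZ}, applied with such a multiplier equal to $1$ outside $\mathcal C_G$, gives
\[
\Big\|Z_G-\int Z_G\,dP_n-\E(\mathcal C_G\setminus\{0\})Z_G\Big\|_2=o(1).
\]
The bound on the overlap of the cones, with Cauchy--Schwarz, now gives
\begin{equation}\label{orth}
\Var\Big(\avg_{G\in S'}c_GZ_G\Big)\le\frac CK\,\mathcal V+o(1)
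\end{equation}
whenever $|c_G|=1$ and $S'\subset S$ has $\#S'\ge\#S/C$.

For $s_0\in\T$, put $z_G=\chi_G(\sigma_t-s_0)$ and
\[
\Theta=\avg_{G\in S}(1-z_G)=\tfrac12\avg_{G\in S}|1-z_G|^2.
\]
If $s_0$ is drawn from the law of $\sigma_t$, the mean of $\int\Theta\,dP_n$ is $\mathcal V$. Fix $s_0$ with $\int\Theta\,dP_n\le\mathcal V$. By \eqref{orth},
\[
\|\Theta\|_2^2\le\mathcal V^2+\frac CK\,\mathcal V+o(1).
\]
For $G_0\in S$, let $S'=\{G\in S:G_0-G\in S\}$. It contains the lattice points, other than $0$ and $G_0$, in a ball of radius $K/2$. So $\#S'\ge\#S/C$ when $K$ is large. Averaging the identity $z_{G_0}=z_Gz_{G_0-G}$ over $S'$ gives
\[
z_{G_0}=2\avg_{G\in S'}z_G-1+\avg_{G\in S'}(1-z_G)(1-z_{G_0-G}).
\]
The last term is at most $C\Theta$ in modulus. We take variances, use \eqref{orth}, and average over $G_0$. The result is $\mathcal V\le C\mathcal V/K+C\mathcal V^2+o(1)$. We fix $K\ge2C$, and obtain
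\[
\mathcal V(t)\le2C\,\mathcal V(t)^2+o(1).
\]
Thus for large $n$, each value $\mathcal V(t)$ is either $o(1)$ or at least $1/(4C)$. Since $\mathcal V$ is continuous in $t$ and $\mathcal V(0)=0$, we conclude that $\sup_t\mathcal V(t)\to0$.

This says that $|\langle U_tf_G,f_G\rangle|\to1$ uniformly in $t$. By Wiener's lemma, the spectral measure of $f_G$ has an atom $k_n(G)$ whose mass tends to $1$. So $f_G$ is within $o(1)$ of a unimodular eigenfunction. The atom lies in the cap \eqref{cap}, so $|k_n(G)|=|G|$, and \eqref{filter} gives $k_n(G)\to G$.

We have $f_Gf_{G'}=f_{G+G'}$, and eigenfunctions with distinct eigenvalues are orthogonal. Hence $k_n(G+G')=k_n(G)+k_n(G')$ for $G,G'\in\mathcal B$ and large $n$. By polarization, the families $(k_n(G))_{G\in\mathcal B}$ and $(G)_{G\in\mathcal B}$ have the same Gram matrix. This proves ($\dagger$) in case (a).

\smallskip
\emph{Step 3: case} (b).
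Fix $i$, and let $z_l(k)=\|\E(\{\tau^lk\})u^{\eta_n}_{\tau^lr_i}\|_2$ for $l=0,1,2$. By Lemma \ref{roth}, the $i$-th term of $J^{\eta_n}(P_n)$ is at most $\sum_kz_0z_1z_2$. A point on the sphere of radius $r=\tau^lr_i$ has
\begin{equation}\label{atom}
\nu_\infty(\{k\})=a(r)^2\,\lambda\{O:k\in O\F\},
\end{equation}
and the whole sphere has mass $N_ia(r)^2$. Vague convergence therefore gives
\[
\sum_kz_l(k)^2\le N_i+o(1),\qquad\max_kz_l(k)\le1+o(1).
\]
So the $i$-th term is at most $N_i+o(1)$. By hypothesis it tends to $N_i$, for every $i$.

It follows that there are $\varepsilon_n\to0$ such that the set $\Xi_n=\{k:z_2(k)\ge1-\varepsilon_n\}$ satisfies $\sum_{\Xi_n}z_0z_1\to N_i$. For large $n$ this set has at most $N_i$ points. Hence it has exactly $N_i$ points, and $z_0,z_1\to1$ on it. Pass to a subsequence along which these points converge. By \eqref{atom}, their limits are distinct, and each limit belongs to $O\F$ for $\lambda$-almost every $O$.

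Thus the shell of radius $r_i$ in $O\F$ is almost surely constant. These shells generate $O\F$ over $\OO$. So $O\F$ is almost surely constant, and hence so are $O\mathcal R$ and $O\Gamma$. We rotate so that $P_\infty=P_*$.

For each $i$ we now have $k_{n,i}\to b_i$ with
\[
\nu_n(\{k_{n,i}\})\to a(b_i)^2,\qquad\nu_n(\{\tau k_{n,i}\})\to a(\tau b_i)^2.
\]
Define a linear map by $L_nb_i=k_{n,i}$. For $G\in\mathcal B$, the component of $X_{G,\kappa}$ with eigenvalue $L_nG$ has norm tending to $1$. Since $\|f_G\|_2=1$, statement ($\dagger$) follows from \eqref{filter}.

\smallskip
\emph{Step 4: conclusion.}
By ($\dagger$) and \eqref{filter}, $\nu_n(\{L_nG\})>0$ for $G\in\mathcal B$ and large $n$. So $f_G$ is within $o(1)$ of a unimodular constant multiple $g_G$ of $\hat\omega(L_nG)/|\hat\omega(L_nG)|$. Define $\sigma:\Omega\to\T$ by $\chi_G\circ\sigma=g_G$ for $G\in\mathcal B$, wherever these limits exist and are non-zero. Let $A_n$ be the inverse transpose of $L_n$. Properties (1) and (2) follow from \eqref{FB}.

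The distance between $\sigma$ and $s_n$ tends to $0$ in probability, and $\Lambda$ is continuous almost everywhere. So the law of $(\omega,A_n\Lambda(\sigma(\omega)))$ under $P_n$ converges to a measure on the diagonal of $\Omega\times\Omega$. The expected number of unmatched points in the unit cube therefore tends to $0$. By (1), the unmatched points form a stationary ergodic process, and this expectation is its density. This gives (3).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Argue by contradiction from Proposition \ref{rigid}. We obtain an open neighbourhood $\mathcal U$ of $\M_*$, a number $\varepsilon>0$, and in case (b) a number $\eta>0$, with the following property. Every ergodic $P\in\mathcal U$ with $J(P)\ge J(P_*)-2\varepsilon$ is a $\delta$-quasicrystal, with a matrix as in the theorem. Here and below we omit the superscript $\eta$.

The functions $J_j$ are continuous and uniformly bounded. Take $\ell$ from Corollary \ref{penalty} with $B>2\sup_{j,P}|J_j(P)|+\varepsilon$, and put
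\[
F_j=J(P_*)-J_j+\ell,\qquad F=J(P_*)-J+\ell.
\]
Then $F(P_*)=0$. If $F(P)\le\varepsilon$, then $P\in\mathcal U$ and $J(P)\ge J(P_*)-2\varepsilon$.

For the measures of Lemma \ref{jitter}, we have $J_j(P_i)\to J_j(P)$ uniformly in $j$. In case (b) this is immediate from the definition. In case (a), choose $m$ equal to $1$ on the support of $\beta_{j_0}$. Then $X[\beta_j]=\Op(\beta_j)X[m]$, and $\Op(\beta_j)$ is a contraction on the $L^2$ space of the coupling. So $F(P_i)\to F(P)$, and Proposition \ref{tangent} applies. It gives $T_0$ and $(c_j)$ such that for $T\in(0,T_0]$, every ergodic minimizer of $TI+\sum c_jF_j$ is a $\delta$-quasicrystal.

It remains to identify the Hamiltonian. Write $J_j(P)=\int\phi_j\,dP$, with $\phi_j$ the integrand in its definition. For finite $\omega$, put
\[
H_j(\omega)=\sum_{x\ne y}(A_0u_0-A_2u_1)(x-y)-A_1\#\omega-\int_{\R^d}\phi_j(\omega-x)\,dx,
\]
and let $H=\sum c_jH_j$. Each $H_j$ is a sum of rapidly decaying interactions, and its mean energy is $F_j$ up to a constant independent of $j$. We check below that $|H_j(\omega)|\le C\#\omega$ uniformly in $j$. It follows that the mean energy of $H$ exists and equals $\sum c_jF_j$ up to a constant.

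In case (a), the integral in $H_j$ equals $\sum_{x,y\in\omega}w_j(x-y)$, where $\hat w_j=\beta_j^2$. By Plancherel's theorem it decreases with $j$, which gives the uniform bound. Thus $H$ has the form (a), with
\[
v=2\sum_jc_j(A_0u_0-A_2u_1-w_j).
\]
The Fourier transform of $v$ is bounded and continuous. That of $\sum c_jw_j$ has compact support, so $v$ is smooth. The radial profiles of the $\beta_j^2$ have uniformly bounded variation and are supported in a fixed compact subset of $(0,\infty)$. One integration by parts in the Hankel transform gives $|w_j(x)|\le C|x|^{-(d+1)/2}$ uniformly in $j$. Each $w_j$ is a Schwartz function, so $v(x)=o(|x|^{-(d+1)/2})$.

In case (b), the integral equals $\sum_{x,y,z\in\omega}W_j(x,y,z)$. Here $W_j$ is a sum of $d$ kernels of the form
\[
\avg_{|t|\le j}\int\psi_0(\xi+\tau t-x)\,\psi_1(\xi-t-y)\,\psi_2(\xi-z)\,d\xi,
\]
with radial Schwartz functions $\psi_l$ independent of $j$. These kernels are continuous and invariant under isometries. Fix one variable, and sum $|W_j|$ over the other two, each ranging over a configuration in $\Omega$. Two factors then have bounded sums and the third is integrable in $\xi$, so the result is bounded uniformly in $j$. This gives the uniform bound on $H_j$. Grouping the terms according to which of $x,y,z$ coincide puts $H$ in the form (b). \qed

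\section{Gibbs measures and diffraction}\label{s.app}

We now translate Theorem \ref{main} into statements about finite systems and their diffraction. Let $H=\sum c_jH_j$ be either of the Hamiltonians above, and let $0<T\le T_0$.

\subsection{Aperiodic Gibbs measures}
Let $\gamma_Q$ be the grand canonical measure in the cube $Q$, with density proportional to $1_\Omega e^{-H/T}$ with respect to $\Pi_Q$. Let $\bar\gamma_Q$ be the law of $\omega-x$, where $\omega$ has law $\gamma_Q$ and $x$ is uniform in $Q$.

The function $h_j(x,\omega)=H_j(\omega\cup\{x\})-H_j(\omega)$ extends continuously to infinite configurations. The energy of inserting a particle at $x$ is $h=\sum c_jh_j$. A probability measure $P$ on $\Omega$ is a \emph{Gibbs measure} if this series converges almost surely, locally uniformly in $x$, and for all measurable $f\ge0$,
\begin{equation}\label{GNZ}
\int\sum_{x\in\omega}f(x,\omega\setminus\{x\})\,dP=\iint f(x,\omega)\,1_{\{\operatorname{dist}(x,\omega)\ge1\}}\,e^{-h(x,\omega)/T}\,dx\,dP.
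\end{equation}
This is the Georgii--Nguyen--Zessin form of the DLR equations \cite{NZ}.

\begin{cor}
Every limit point of $\bar\gamma_Q$ as $|Q|\to\infty$ is a mixture of Gibbs measures with the following two properties. Each is carried by the configurations which are $\delta$-close to one fixed model set $A\Lambda(s)$. None is invariant under any non-zero translation.
\end{cor}

\begin{proof}
Let $P$ be a limit point. Place independent copies of $\gamma_Q$ in a grid of cubes separated by corridors of width $1$, with a uniformly random offset. This gives $P^Q\in\M$ with the same limit points as $\bar\gamma_Q$. For any $P'\in\M$ with $I(P')<\infty$, the finite-volume variational principle gives
\begin{align*}
|Q|\,(TI+V)(P^Q)&=T\Ent(\gamma_Q\mid\Pi_Q)+\int H\,d\gamma_Q+o(|Q|)\\
&\le|Q|\,(TI+V)(P')+o(|Q|).
\end{align*}
By lower semi-continuity, $P$ is an equilibrium state.

We claim that $\sup_{|x|\le r}|h_j(x,\omega)|$ has mean at most $C_r$ under $P$ and under all $\bar\gamma_Q$, uniformly in $j$. In case (b) it is bounded pointwise. In case (a), the function $g=\sum_{y\in\omega}w_j(\cdot-y)$ has spectrum in a fixed ball, so
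\[
\sup_{|x|\le r}|g(x)|^2\le C_r\int(1+|y|)^{-d-1}|g(y)|^2\,dy.
\]
The mean of the right side is bounded, by Plancherel's theorem for $\bar\gamma_Q$ and by the spectral theorem for $P$. This proves the claim. So the series for $h$ converges, with tails that are small in mean, uniformly in $Q$.

Take $f=f_0(x,\omega)\,g_0(h(x,\omega))$, where $f_0$ and $g_0$ are continuous with compact support. Then \eqref{GNZ} holds for $\bar\gamma_Q$ up to a boundary error $o(1)$. Replacing $h$ by a long partial sum changes both sides by a uniformly small amount, and turns them into integrals of continuous functions on $\Omega$. We pass to the limit in $Q$, remove the truncation, and let $g_0\uparrow1$. This shows that $P$ is a Gibbs measure.

Equation \eqref{GNZ} is preserved by conditioning on any random variable which is unchanged by adding a point. We condition first on the ergodic component, which is a $\delta$-quasicrystal by Theorem \ref{main}, and then on $\sigma$. The resulting Gibbs measures have the first property by (3). They have the second by (1), since $\R^d$ acts freely on $\T$.
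\end{proof}

\subsection{Bragg peaks with forbidden symmetry}
Quasicrystals are recognized in experiments by their diffraction patterns. For the pair potential, Theorem \ref{main} locates the peaks exactly.

\begin{cor}
Let $P$ be an ergodic equilibrium state in case \textup{(a)}. There is $A\in O(d)$ such that
\[
\Big|\,\nu_P(\{AG\})^{1/2}-|a(G)|\,\Big|\le\delta\,(1+\rho_*|G|)\qquad\text{for all }G\in\F.
\]
\end{cor}

\begin{proof}
Compare the limits \eqref{FB} at $k=AG$ for $\omega$ and for $A\Lambda(\sigma(\omega))$. The second has modulus $|a(G)|$ almost surely. Each matched pair contributes at most $\delta|G|$ to the difference of the sums, and the unmatched points have density at most $\delta$.
\end{proof}

Given any finite $\Gamma$-invariant subset of $\F$, we can therefore choose $\delta$ so that all its points appear, after a rotation, as Bragg peaks with nearly the ideal intensities. If the subset contains $\mathcal B$, these peaks generate a group of rank $2d$ with exact icosahedral or tenfold symmetry. No periodic crystal has such a pattern, however large its cell. We do not claim that $P$ is exactly invariant under $A\Gamma A^{-1}$, and we do not exclude further weak peaks.

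\begin{thebibliography}{99}

\bibitem{BG} M. Baake and U. Grimm. \emph{Aperiodic Order, Vol.~1}. Cambridge University Press, 2013.

\bibitem{BDL} K. Barkan, H. Diamant and R. Lifshitz. Stability of quasicrystals composed of soft isotropic particles. \emph{Phys. Rev. B}, 83:172201, 2011.

\bibitem{BL} X. Blanc and M. Lewin. The crystallization conjecture: a review. \emph{EMS Surv. Math. Sci.}, 2:255--306, 2015.

\bibitem{Ca} A.~P. Calder\'on. Ergodic theory and translation-invariant operators. \emph{Proc. Nat. Acad. Sci. USA}, 59:349--353, 1968.

\bibitem{Dz} M. Dzugutov. Formation of a dodecagonal quasicrystalline phase in a simple monatomic liquid. \emph{Phys. Rev. Lett.}, 70:2924--2927, 1993.

\bibitem{EDPG} M. Engel, P.~F. Damasceno, C.~L. Phillips and S.~C. Glotzer. Computational self-assembly of a one-component icosahedral quasicrystal. \emph{Nature Materials}, 14:109--116, 2015.

\bibitem{vEKM} A.~C.~D. van Enter, H. Koivusalo and J. Mi\c{e}kisz. Sturmian ground states in classical lattice-gas models. \emph{J. Stat. Phys.}, 178:832--844, 2020.

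\bibitem{vEM} A.~C.~D. van Enter and J. Mi\c{e}kisz. Breaking of periodicity at positive temperatures. \emph{Comm. Math. Phys.}, 134:647--651, 1990.

\bibitem{vEZ} A.~C.~D. van Enter and B. Zegarli\'nski. Non-periodic long-range order for one-dimensional pair interactions. \emph{J. Phys. A}, 30:501--505, 1997.

\bibitem{Fu} H. Furstenberg. Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions. \emph{J. Analyse Math.}, 31:204--256, 1977.

\bibitem{GZ} H.-O. Georgii and H. Zessin. Large deviations and the maximum entropy principle for marked point random fields. \emph{Probab. Theory Related Fields}, 96:177--204, 1993.

\bibitem{Hu} J.~E. Humphreys. \emph{Reflection Groups and Coxeter Groups}. Cambridge University Press, 1990.

\bibitem{Is} R.~B. Israel. Existence of phase transitions for long-range interactions. \emph{Comm. Math. Phys.}, 43:59--68, 1975.

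\bibitem{KT} T. Kucherenko and D.~J. Thompson. Measures of maximal entropy on subsystems of topological suspension semi-flows. arXiv preprint, 2019.

\bibitem{LS} D. Levine and P.~J. Steinhardt. Quasicrystals: a new class of ordered structures. \emph{Phys. Rev. Lett.}, 53:2477--2480, 1984.

\bibitem{MT} J. Mi\c{e}kisz and S. Taati. Quasicrystalline Gibbs states in 4-dimensional lattice-gas models with finite-range interactions. arXiv:2512.24436.

\bibitem{NZ} X.~X. Nguyen and H. Zessin. Integral and differential characterizations of the Gibbs process. \emph{Math. Nachr.}, 88:105--115, 1979.

\bibitem{OA} OpenAI. A radial continuum phase transition with algebraic decay. Preprint, github.com/openai/math, 2026.

\bibitem{Ra} C. Radin. Low temperature and the origin of crystalline symmetry. \emph{Internat. J. Modern Phys. B}, 1:1157--1191, 1987.

\bibitem{Ri} T. Richthammer. Translation-invariance of two-dimensional Gibbsian point processes. \emph{Comm. Math. Phys.}, 274:81--122, 2007.

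\bibitem{SBGC} D. Shechtman, I. Blech, D. Gratias and J.~W. Cahn. Metallic phase with long-range orientational order and no translational symmetry. \emph{Phys. Rev. Lett.}, 53:1951--1953, 1984.

\bibitem{Su} A. S\"ut\H{o}. Crystalline ground states for classical particles. \emph{Phys. Rev. Lett.}, 95:265501, 2005.

\bibitem{Ta} L. Tartar. Compensated compactness and applications to partial differential equations. In \emph{Nonlinear Analysis and Mechanics: Heriot--Watt Symposium IV}, pages 136--212. Pitman, 1979.

\end{thebibliography}

\end{document}
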